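# Many-body quantum chaos without disorder: Random matrix statistics of a nearest-neighbour kicked Ising chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum chaos seeks a dynamical reason why the spectra of simple quantum systems follow random matrix theory (RMT). For spin chains, Kos, Ljubotina and Prosen [Phys. Rev. X 8, 021062 (2018)] derived two orders of the RMT spectral form factor after replacing the Ising phases by independent random numbers. Later exact results for local qubit chains average over disorder and do not reach the Heisenberg time. Here we prove RMT statistics on the scale of the level spacing for a deterministic chain of $\ell$ spins 1/2 with nearest-neighbour coupling. The model is the self-dual kicked Ising chain in a binary field pattern with period $2^\ell-1$ in time, perturbed by an exponentially weak uniform field. All correlation functions of its quasi-energies converge to those of the circular orthogonal ensemble. In particular, the time-averaged form factor of this single propagator converges to the complete RMT curve, including all orders of the ramp and the plateau. The mechanism is arithmetic: the matrix elements of the perturbation are character sums over a finite field, which become independent as one moves along the spectrum.

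## I. Introduction

The spectra of very simple quantum systems fluctuate like those of large random matrices. For systems with a chaotic classical limit this is the conjecture of Bohigas, Giannoni and Schmit [1]. Periodic-orbit theory explains it through the spectral form factor $K(t)$, whose leading order is due to Berry [2], the second to Sieber and Richter [3], and the remaining ones to Müller et al. [4]. The conjecture concerns one fixed system, with no average other than that along its spectrum.

Chains of spins 1/2 display the same statistics but have no classical orbits. Kos, Ljubotina and Prosen [5] found a substitute for orbit pairing in kicked Ising models. They replaced the $N=2^\ell$ Ising phases by independent random numbers, obtained $K(t)\simeq 2t-2t^2/N$, and conjectured that all further orders also agree with RMT. They left open how to dispense with the random phases and how to treat nearest-neighbour coupling.

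The two leading orders have since been derived in all three Dyson classes under the same approximation [6]. For local interactions the linear ramp has been obtained at large local dimension [7]. It has been proved for the disordered self-dual kicked Ising chain and other dual-unitary circuits [8], and transferred to certain static Hamiltonians [9]. These local results average over disorder and keep the number of Floquet periods fixed as the system grows. They do not reach the Heisenberg time $t_{\rm H}=N$, at which individual levels are resolved. On that scale, universality has recently been proved for single-particle Anderson models [10], which have as many random parameters as states.

Here we prove RMT statistics on the Heisenberg scale for a nearest-neighbour kicked Ising chain with no random parameter at all. We start from a Clifford point whose spectrum is equidistant and add a weak uniform field. We show that the matrix elements of this field between nearby levels behave as independent Gaussian variables when the position in the spectrum is varied. Distant levels can be eliminated, and what remains is a Dyson Brownian motion, which has time to equilibrate.

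Several ingredients have precedents. Clifford circuits of maximal period were used to construct unbiased bases [11], and to prove eigenstate thermalization by Ippoliti and Long [12] and by Tsuji [13]. Our normal form and the bound on single matrix elements are those of Ref. [12]. The single-particle analogue is the quantum cat map, for which RMT statistics under perturbation was observed numerically [14]. Comparison with a Gaussian matrix in a small spectral window is used in Ref. [10]. We rely on two substantial results: Katz's theory of finite-field Mellin transforms [15], whose Chapter 14 treats a single sum of the kind we meet, and the universality theorem of Landon, Sosoe and Yau [16].

### A. Spectral statistics of a single Floquet operator

Let $U$ be a unitary of dimension $N$ with eigenvalues $e^{-i\varphi_j}$. For a continuous, compactly supported function $\phi$ on $\mathbb R^k$, the $k$-point statistic is

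$$
\mathcal C_k[\phi]=\int_0^{2\pi}\frac{d\varphi}{2\pi}\sum_{j_1,\dots,j_k\ \rm distinct}\phi\Big(\frac{N(\varphi_{j_1}-\varphi)}{2\pi},\dots,\frac{N(\varphi_{j_k}-\varphi)}{2\pi}\Big),\tag{1}
$$

with differences taken in $(-\pi,\pi]$. In the circular orthogonal ensemble (COE) its mean tends to $\int\phi R_k$. The translation-invariant functions $R_k$ are also the bulk limits of the Gaussian orthogonal ensemble (GOE) [17].

We write $K(t)=|\mathrm{tr}\,U^t|^2$, with no ensemble average. The COE prediction is $N\mathcal K(t/N)$, where

$$
\mathcal K(\tau)=\begin{cases}2\tau-\tau\ln(1+2\tau),&0\le\tau\le1,\\[1mm] 2-\tau\ln\dfrac{2\tau+1}{2\tau-1},&\tau\ge1.\end{cases}\tag{2}
$$

The function $\mathcal K(|\tau|)$ is the Fourier transform of $\delta(x)+R_2(x,0)-1$ [17].

## II. Character sum representation of the propagator

We take an open chain of $\ell\ge3$ spins and a propagator from the family of Ref. [5],

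$$
U=U_0\,e^{-i\epsilon O},\qquad U_0=VW_0,\qquad V=e^{-i\frac\pi4\sum_x\sigma^{(1)}_x},\qquad
W_0=e^{-i\frac\pi4\left(\sum_{x<\ell}\sigma^{(3)}_x\sigma^{(3)}_{x+1}+\sum_x\beta_x\sigma^{(3)}_x\right)},\tag{3}
$$

where $\beta_x\in\{0,1\}$ is a fixed pattern. The perturbation is

$$
O=\sum_{a=1}^Mg_aZ_a,\qquad M\le\ell^2,\qquad\sum_ag_a^2=1,\qquad\max_a|g_a|\le\ell^{-1/4}.\tag{4}
$$

The $g_a$ are real and the $Z_a$ are distinct nonempty products of operators $\sigma^{(3)}_x$. The main example is the uniform field $O=\ell^{-1/2}\sum_x\sigma^{(3)}_x$. A uniform change of the Ising coupling, which breaks dual unitarity, is also allowed, as is a power-law tail of couplings. We parametrize the strength by

$$
\epsilon=2\pi\sqrt{T/N}.\tag{5}
$$

Let $A$ be the tridiagonal matrix over $\mathbb F_2$ with ones next to the diagonal and with diagonal $(\beta_1+1,\beta_2,\dots,\beta_{\ell-1},\beta_\ell+1)$. We call the pattern *admissible* if the characteristic polynomial of $A$ is the minimal polynomial of $\gamma+\gamma^{-1}$, for some generator $\gamma$ of $\mathbb F_N^\times$.

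Admissible patterns exist for every $\ell$. If $\gamma+\gamma^{-1}\in\mathbb F_{2^m}$, then $\gamma^{2^m}=\gamma^{\pm1}$, which is impossible for $m\le\ell/2$. The minimal polynomial therefore has degree $\ell$. Every irreducible polynomial over $\mathbb F_2$ is the characteristic polynomial of such a tridiagonal matrix, which can be computed efficiently [18].

**Theorem.** *Fix $k\ge1$ and put $c_k=[1000(k+2)(k+6)]^{-1}$. For each $\ell$ take any admissible pattern and any $O$ satisfying (4). Suppose that $T\to\infty$, with $T\le\ell^{c_k}$ for large $\ell$. Then, for every continuous compactly supported $\phi$,*

$$
\lim_{\ell\to\infty}\mathcal C_k[\phi]=\int\phi\,R_k.\tag{6}
$$

*Under the hypothesis for $k=2$, and for all $0\le\tau_1<\tau_2$,*

$$
\lim_{\ell\to\infty}\frac1{N^2}\sum_{\tau_1N<t\le\tau_2N}K(t)=\int_{\tau_1}^{\tau_2}\mathcal K(\tau)\,d\tau.\tag{7}
$$

For example, $T=\ln\ell$ works for all $k$. Thus the nearest-neighbour chain with longitudinal fields $\frac\pi4\beta_x+2\pi\sqrt{\ln\ell/(\ell\,2^{\ell})}$ has all the local correlations of the COE.

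The proof begins by diagonalizing $U_0$. Let $L=N-1$, and let $\psi(y)=(-1)^{\mathrm{Tr}\,y}$ be the additive character of $\mathbb F_N$. Appendix A constructs an orthonormal basis $|y\rangle$, $y\in\mathbb F_N$, in which, up to constant phases,

$$
U_0|y\rangle=|\gamma y\rangle,\qquad Z_a|y\rangle=\psi(\nu_ay)\,|y+\mu_a\rangle.\tag{8}
$$

The products $c_a=\mu_a\nu_a$ are nonzero and pairwise distinct.

With the multiplicative characters $\chi_n(\gamma^r)=e^{2\pi inr/L}$, $n\in\mathbb Z_L$, the vectors

$$
|\chi_n\rangle=L^{-1/2}\sum_{y\ne0}\chi_n(y)|y\rangle
$$

have eigenvalues $e^{-2\pi in/L}$. The one remaining state, $|{*}\rangle=|y=0\rangle$, is degenerate with $|\chi_0\rangle$.

Put $o^a_{nm}=LN^{-1/2}\langle\chi_n|Z_a|\chi_m\rangle$. The substitution $y=\mu_az/(1+z)$ gives, up to a phase independent of $n$,

$$
o^a_{n+i,n+j}=\frac1{\sqrt N}\sum_{z\ne0,1}\chi_n(z)\Psi^a_{ij}(z),\qquad
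\Psi^a_{ij}(z)=\chi_j(z)\,\chi_{i-j}(1+z)\,\psi\Big(\frac{c_az}{1+z}\Big).\tag{9}
$$

Weil's bound gives $|o^a_{nm}|\le2$. The elements involving $|{*}\rangle$, normalized in the same way, have modulus at most one.

The operator $W_0^{1/2}U_0W_0^{-1/2}$ is a symmetric unitary, and $W_0^{1/2}$ commutes with every $Z_a$. The phases of the nondegenerate eigenvectors can therefore be chosen so that all $o^a_{nm}$ with $n,m\ne0$ are real. We call such a choice a *real gauge*.

From now on $\langle\cdots\rangle$ denotes the uniform average over the position $n\in\mathbb Z_L$. A product $\prod_{s=1}^po^{a_s}_{n+i_s,n+j_s}$ is *closed* if the multisets $\{i_s\}$ and $\{j_s\}$ coincide. Closed products do not depend on the phases of the eigenvectors. Let $\zeta^a_{ij}=\zeta^a_{ji}$ be otherwise independent random variables with the semicircle law on $[-2,2]$, which has variance one.

**Proposition 1.** *There is an absolute constant $C$ such that every closed product, with arbitrary $i_s,j_s\in\mathbb Z_L$, satisfies*

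$$
\Big|\Big\langle\prod_{s=1}^po^{a_s}_{n+i_s,n+j_s}\Big\rangle-\mathbb E\prod_{s=1}^p\zeta^{a_s}_{i_sj_s}\Big|\le C^pN^{-1/2}.\tag{10}
$$

The proof is in Appendix B. Equation (10) takes over the role of the random phase assumption of Ref. [5].

## III. Kicked Ising chain: From character sums to random matrices

Fix a position $n$. Let $D$ be the operator equal to $m$ on the level $n+m$, for $|m|\le\Lambda_*=(L-1)/2$, and let $X=L\epsilon O/2\pi$. Up to a constant phase,

$$
U=e^{-2\pi iD/L}\,e^{-2\pi iX/L},\qquad X_{ij}=\sqrt T\sum_ag_a\,o^a_{n+i,n+j}.\tag{11}
$$

Let $\xi$ be the multiset of $E\in(-L/2,L/2]$ for which $e^{-2\pi iE/L}$ is an eigenvalue of (11). For a smooth, compactly supported $\phi$, let $\Phi(\xi)$ be the sum of $\phi$ over ordered $k$-tuples of distinct members of $\xi$.

Write $X_\Lambda$ for the compression of $X$ to the window $|m|\le\Lambda$, and use the same letter $D$ on that window. Let $Y$ be a real symmetric matrix of size $2\Lambda+1$ with independent standard Gaussian entries on and above the diagonal. Constants $C$ may depend on $k$ and $\phi$, but not on $\ell$, $T$, $\Lambda$, the pattern or $O$.

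The following three steps are proved in Appendixes C, D and E. The first removes distant levels.

**Proposition 2.** *For $1\le T\le\ell$ and $C\le\Lambda\le\ell$,*

$$
\big|\langle\Phi(\xi)\rangle-\langle\Phi(\mathrm{spec}(D+X_\Lambda))\rangle\big|\le C\,T^{k+2}\Lambda^{-1/50}.
$$

The second replaces the character sums by Gaussian variables.

**Proposition 3.** *If $T\le\Lambda$, $\Lambda\to\infty$ and $\Lambda^{k+6}\le C\ell^{1/10}$, then*

$$
\langle\Phi(\mathrm{spec}(D+X_\Lambda))\rangle-\mathbb E\,\Phi(\mathrm{spec}(D+\sqrt T\,Y))\to0.
$$

The third describes the relaxation of the equidistant spectrum.

**Proposition 4.** *If $\kappa\ge2$ is fixed, $\Lambda=\lceil T^\kappa\rceil$ and $T\to\infty$, then $\mathbb E\,\Phi(\mathrm{spec}(D+\sqrt T\,Y))\to\int\phi R_k$.*

To prove the Theorem, take $\kappa=100(k+2)$ and $\Lambda=\lceil T^\kappa\rceil$. The condition $T\le\ell^{c_k}$ makes all three propositions applicable, so $\langle\Phi(\xi)\rangle\to\int\phi R_k$.

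Applying this to $\int_0^1\phi(x_1-s,\dots,x_k-s)\,ds$ turns the average over $n$ into the continuous average in (1), with $L$ in place of $N$. The correlation measures are positive, so the convergence survives uniformly small changes of $\phi$ within a fixed compact set. We may therefore replace $L$ by $N$ and admit continuous $\phi$. This proves (6).

For the form factor, let $\phi$ be continuous and compactly supported on $\mathbb R$, with Fourier transform $\hat\phi(\tau)=O(\tau^{-2})$. Poisson summation gives, for large $N$,

$$
\frac1{N^2}\sum_{t\in\mathbb Z}\hat\phi(t/N)K(t)=\frac1N\sum_{j,j'}\phi\Big(\frac{N(\varphi_j-\varphi_{j'})}{2\pi}\Big).
$$

By (6), the right-hand side tends to

$$
\phi(0)+\int\phi(x)R_2(x,0)\,dx=\hat\phi(0)+\int\hat\phi(\tau)\,\mathcal K(|\tau|)\,d\tau.
$$

The term $t=0$ on the left is exactly $\hat\phi(0)$. Now choose $\hat\phi$ to be Selberg's majorant or minorant of the indicator of $[\tau_1,\tau_2]$. These have continuous, compactly supported transforms and arbitrarily small $L^1$ error [19]. Since $K(t)\ge0$ and $\mathcal K\le1$, Eq. (7) follows.

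## IV. Conclusion

We have proved that a deterministic nearest-neighbour spin chain has the local spectral statistics of the COE. The result contains every order in $t/t_{\rm H}$, the plateau and all higher correlation functions. It uses neither random phases nor a disorder average.

Its scope is restricted in three ways. The field patterns are special, the perturbation is exponentially weak, and the time average in (7) runs over a fixed fraction of $t_{\rm H}$. Nothing is claimed about $K(t)$ at fixed $t$, or about the random phase model and the strongly coupled power-law chains studied in Ref. [5].

Several questions remain: i) whether the statistics can be followed to much larger $\epsilon$; ii) what happens for a typical binary pattern, where the unperturbed spectrum can be highly degenerate; iii) whether a field on a single site suffices, in which case Proposition 1 still applies but the limiting entries are not Gaussian.

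## Appendixes

### Appendix A: Normal form of the Clifford point

Label Pauli strings, modulo phases, by the exponents $(\mathbf a,\mathbf b)\in\mathbb F_2^\ell\times\mathbb F_2^\ell$ of $\sigma^{(1)}$ and $\sigma^{(3)}$. Conjugation by $e^{-i\pi P/4}$ fixes the strings that commute with $P$ and multiplies the others by $P$. Hence $W_0$ acts as $(\mathbf a,\mathbf b)\mapsto(\mathbf a,\mathbf b+A\mathbf a)$, and $V$ acts as $(\mathbf a,\mathbf b)\mapsto(\mathbf a+\mathbf b,\mathbf b)$. Both maps are involutions, and their product $S$ satisfies

$$
S+S^{-1}=A\oplus A.
$$

For an admissible pattern the labels thus form a two-dimensional vector space over $\mathbb F_N$, with $\gamma+\gamma^{-1}$ acting as $S+S^{-1}$. The map $S$ is linear over this field and obeys $(S+\gamma)(S+\gamma^{-1})=0$. The labels $(0,\mathbf b)$ form a line $\mathcal Z$ which $S$ does not preserve. So $S$ has two eigenlines, with eigenvalues $\gamma^{\pm1}$, and $\mathcal Z$ is neither of them.

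The commutation form $\omega$ is $S$-invariant, so $\omega(\lambda v,v')=\omega(v,\lambda v')$ for $\lambda\in\mathbb F_N$. Every field element is a square, so every line is isotropic. We can therefore normalize eigenvectors $e_\pm$ so that $\omega(\mu e_+,\nu e_-)=\mathrm{Tr}(\mu\nu)$. By uniqueness of the irreducible representation of the Pauli relations, there is a basis in which the string labelled $\mu e_++\nu e_-$ acts as $|y\rangle\mapsto\psi(\nu y)|y+\mu\rangle$, up to a phase.

The permutation $\Pi|y\rangle=|\gamma y\rangle$ acts on labels as $S$. Hence $U_0\Pi^{-1}$ commutes with all strings up to signs, and is proportional to a string with some label $v$. Changing the basis by the string labelled $(1+S)^{-1}v$ removes this factor and changes the other strings only by signs. This gives (8).

Finally, the labels of the $Z_a$ are distinct nonzero multiples $\lambda_a(\mu_0,\nu_0)$ of one vector in $\mathcal Z$, and $\mu_0\nu_0\ne0$. Squaring is injective in characteristic two, so the $c_a=\lambda_a^2\mu_0\nu_0$ are distinct and nonzero.

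### Appendix B: Independence of the matrix elements

We use the following facts from Ref. [15]. They concern perverse sheaves $\mathcal N$ on the multiplicative group over $\mathbb F_N$ that are pure of weight zero and have no Kummer constituent. Write $t_{\mathcal N}$ for the trace function, $\mathrm{rk}\,\mathcal N$ for the generic rank, and $\mathcal S(\mathcal N,\chi)=\sum_z\chi(z)t_{\mathcal N}(z)$.

**(a)** (Chapters 2–6.) These objects are representations of groups $G_{\rm geom}\subset G_{\rm arith}$. The tensor product is middle convolution $*$, which differs from ordinary convolution only by Kummer constituents. The dimension is the Euler characteristic, and $|\mathcal S|\le\dim\mathcal N$. Duality conjugates $\mathcal S$. Also, $\mathcal S$ is multiplicative under $*$, unless $\bar\chi$ occurs in the local monodromy of a factor at $0$ or $\infty$.

**(b)** (Chapter 7.) The average of $\mathcal S(\mathcal N,\chi)$ over all $\chi$ is $t_{\mathcal N}(1)$. This equals the trace of Frobenius on the $G_{\rm geom}$-invariants, with an error of at most $N^{-1/2}\,\mathrm{rk}\,\mathcal N$.

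**(c)** (Chapter 28, from the Euler–Poincaré formula.) One has $\mathrm{rk}(\mathcal N*\mathcal N')\le\mathrm{rk}\,\mathcal N\,\dim\mathcal N'+\dim\mathcal N\;\mathrm{rk}\,\mathcal N'$.

**(d)** (Corollary 8.3.) Suppose a geometrically irreducible object is not geometrically isomorphic to any nontrivial multiplicative translate of itself. Then it is irreducible under the identity component of $G_{\rm geom}$.

*The objects.* Call $\alpha=(a,\{i,j\})$ a class, and fix an ordering of each unordered pair. Let $\mathcal N_\alpha$ be the rank-one object with trace function $-N^{-1/2}\Psi^a_{ij}$. By (9), $o^a_{n+i,n+j}$ equals $\mathcal S(\mathcal N_\alpha,\chi_n)$ up to a constant phase. The reversed element corresponds to the dual $\mathcal N_\alpha^\vee$.

The sheaf is tame at $0$ and $\infty$. Its only other singularity is $z=1$, where the Swan conductor is one because $c_a\ne0$. Hence $\dim\mathcal N_\alpha=2$, and no nontrivial translate is isomorphic to it. By (d), its geometric group contains $SL_2$.

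*Different classes have different adjoint representations.* Put $c=c_a$, $d=j-i$ and

$$
\mathrm{Kl}_d(y)=\sum_{r\ne0}\chi_d(r)\,\psi(r+y/r).
$$

For $w\ne0,1$, substitute $r=(1+z)/(1+zw)$. As $z$ runs over the elements other than $0,1,1/w$, so does $r$. Moreover,

$$
\frac{zw}{1+zw}+\frac z{1+z}=1+\frac{rw+1/r}{1+w}.
$$

Restoring the terms $r=1$ and $r=1/w$, and rescaling $r$, gives

$$
\sum_z\Psi^a_{ij}(zw)\overline{\Psi^a_{ij}(z)}=\psi(c)\bar\chi_d(c)\,\chi_i(w)\chi_d(1+w)\,\mathrm{Kl}_d\big(c^2\varkappa(w)\big)-\chi_i(w)-\chi_j(w),\tag{B1}
$$

where $\varkappa(w)=w/(1+w)^2$. The same identity holds over every finite extension of $\mathbb F_N$.

The Kloosterman sheaf of $\mathrm{Kl}_d$ is irreducible of rank two. It is tame at $0$ with characters $1$ and $\chi_d$, it has slopes $1/2$ at $\infty$, and it is not isomorphic to any nontrivial translate of itself [20].

In the variable $v=1/(1+w)$ the map $\varkappa$ is the Artin–Schreier double cover $y=v^2+v$. Two irreducible sheaves have a common constituent on this cover only if they agree, possibly after twisting by $\psi(y)$. Such a twist changes the slopes to $1$, so it cannot occur here. Consequently the pull-back of $\mathrm{Kl}_d(c^2y)$ is irreducible, and for fixed $d$ it determines $c$.

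Let $\mathrm{Ad}_\alpha$ be the nontrivial summand of $\mathcal N_\alpha*\mathcal N_\alpha^\vee$. The last two terms of (B1) are Kummer sheaves. By (a) and Chebotarev's theorem, $\mathrm{Ad}_\alpha$ agrees geometrically, on a dense open set, with the sheaf of the first term. Its local monodromy at $w=0$ has characters $\{\chi_i,\chi_j\}$, which determine $\{i,j\}$. The preceding paragraph then determines $c_a$, and hence $a$. So the $\mathrm{Ad}_\alpha$ are pairwise non-isomorphic.

Now consider the geometric group of a direct sum of distinct $\mathcal N_\alpha$, and its image in $\prod_\alpha PGL_2$. This image surjects onto each factor. All automorphisms of $PGL_2$ are inner, so by Goursat's lemma it surjects onto each pair of factors. By Ribet's lemma it is the whole product. Hence

$$
G_{\rm geom}\supset\prod_\alpha SL_2.\tag{B2}
$$

*Moments.* By (a), a product of $p$ elements is, up to a constant phase, the Mellin transform of a $p$-fold convolution, apart from at most $2p$ values of $n$. That convolution has dimension $2^p$ and, by (c), rank at most $p2^{p-1}$. All errors in applying (b) are therefore at most $C^pN^{-1/2}$.

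If some class occurs an odd number of times, the element $-1$ of the corresponding $SL_2$ acts as $-1$. There are then no invariants, and the moment of the $\zeta$'s vanishes as well.

Otherwise each class occurs $2m_\alpha$ times. Evaluating the closed product in a real gauge shows that it equals $\prod_\alpha|\mathcal S(\mathcal N_\alpha,\chi_n)|^{2m_\alpha}$, again apart from at most $2p$ values of $n$. By (B2), the invariants in $\bigotimes_\alpha(\mathcal N_\alpha\otimes\mathcal N_\alpha^\vee)^{\otimes m_\alpha}$ are spanned by contractions. These are fixed by $\prod_\alpha GL_2$, and thus by Frobenius. Their dimension is the product of the Catalan numbers of the $m_\alpha$, which is the moment of the $\zeta$'s. This proves Proposition 1.

### Appendix C: Elimination of distant levels

Let $\phi$ be supported in $[-R,R]^k$, with $R\ge1$. Put $y_{ij}=\sum_ag_a\zeta^a_{ij}$. Since $\sum_a|g_a|\le\ell$, we have $\|X\|\le\ell\sqrt{TN}$, and every entry of $X$ is at most $2\ell\sqrt T$ in modulus.

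*A fourth-moment bound.* Let $u\ge0$ and $f$ be real functions of $m$, regarded as functions of $D$. Then

$$
\big\langle\|u^{1/2}XfXu^{1/2}\|_{\rm HS}^2\big\rangle\le CT^2\Big[\|u\|_2^2\Big(\sum_mf_m\Big)^2+\|u\|_1^2\|f\|_2^2+N^{-0.45}\|u\|_1^2\|f\|_1^2\Big].\tag{C1}
$$

To see this, expand $\mathrm{tr}(uXfXuXfX)$. By Proposition 1, the average of $X_{m_1m_2}X_{m_2m_3}X_{m_3m_4}X_{m_4m_1}$ equals $T^2$ times the same moment of the $y_{ij}$, up to $CT^2\ell^4N^{-1/2}$. That moment is bounded if $m_2=m_4$, and equals $\delta_{m_1m_3}$ otherwise.

The terms involving $|{*}\rangle$ fit into the last part of (C1), because the modulus of the weight of that state averages to $\|u\|_1/L$ or $\|f\|_1/L$.

*Truncated propagators.* For $\Lambda\le\Lambda_*$, define $\xi_\Lambda$ in the same way as $\xi$, from the unitary

$$
e^{-2\pi iD/L}\,\frac{1-i\pi X_\Lambda/L}{1+i\pi X_\Lambda/L}.
$$

Call two configurations *$\delta$-close* if some matching moves points by at most $\delta$ and covers all points of both in $[-R,R]$. The eigenphases of two unitaries can be matched within $\frac\pi2\|U-U'\|$. Hence $\xi$ and $\xi_{\Lambda_*}$ are $\delta$-close with $\delta=C\|X\|^3/L^2\le CN^{-1/20}$. Likewise, for $\Lambda\le\ell$, the configurations $\xi_\Lambda$ and $\mathrm{spec}(D+X_\Lambda)$ are $C\ell^5/N$-close.

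*Effective Hamiltonian.* Let $1\le\eta\le\min(\Lambda,L/4)$ and $|E|\le\eta/2$, and put $\Theta=\pi(D-E)/L$. The multiplicity of $E$ in $\xi_\Lambda$ is the dimension of the kernel of $\sin\Theta+(\pi/L)\cos\Theta\,X_\Lambda$.

Let $P$ project onto $|m|\le\eta$. On the window define

$$
u_m=\frac1{|m|+\eta},\qquad B=u^{1/2}Xu^{1/2},\qquad\Gamma=(1-P)\,\frac\pi L\,u^{-1}\cot\Theta.
$$

On the range of $1-P$ we have $|\Theta|\le3\pi/4$, so $|\sin\Theta|\ge|\Theta|/4$. This gives $\|\Gamma\|\le16$ and $0\le\partial_E\Gamma\le256\,u$. If $\|B\|\le1/64$, eliminating the range of $1-P$ leaves the Hermitian matrix

$$
h_\Lambda(E)=\frac L\pi P\tan\Theta+Pu^{-1/2}\,\mathcal T(B,\Gamma)\,u^{-1/2}P,\qquad\mathcal T(B,\Gamma)=B(1+\Gamma B)^{-1}.\tag{C2}
$$

Since $\partial_E\mathcal T=-\mathcal T(\partial_E\Gamma)\mathcal T\le0$, we have $\partial_Eh_\Lambda\le-1$. Each ordered eigenvalue of $h_\Lambda$ thus decreases with slope at most $-1$. Its zero, if there is one, is a point of $\xi_\Lambda$, and all points with $|E|\le\eta/2$ arise in this way.

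*Doubling the window.* Let $\Lambda<\Lambda'\le\min(2\Lambda,\Lambda_*)$ and $\eta=\Lambda^{1/20}$, and take $B$ on the larger window. Split $\Gamma=\Gamma_1+\Gamma_2$, where $\Gamma_2$ lives on the shell $\Lambda<|m|\le\Lambda'$. Let $B_{22}$ be the compression of $B$ to that shell.

Apply (C1) three times: with $f=u$, with both functions restricted to the shell, and with $f=u\Gamma_2(0)$. The last function is odd in $m$, so its sum vanishes. We obtain

$$
\langle\|B\|^4\rangle\le\frac{CT^2\ln^2\Lambda}{\eta},\qquad\langle\|B_{22}\|^4\rangle\le\frac{CT^2}{\Lambda^{0.45}},\qquad\langle\|B\Gamma_2(0)B\|^2\rangle\le\frac{CT^2\ln^2\Lambda}{\Lambda^{0.45}}.
$$

Outside a fraction $CT^2\Lambda^{-1/21}$ of the positions $n$, therefore, $\|B\|\le1/64$ and the other two norms are at most $\Lambda^{-1/10}$.

For $|E|\le R+2$ we have $\|\Gamma_2(E)-\Gamma_2(0)\|\le C/\Lambda$. The matrix $B'=\mathcal T(B,\Gamma_2)$ thus satisfies

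$$
\|B'-B\|=\big\|-B\Gamma_2B+B\Gamma_2B\Gamma_2B(1+\Gamma_2B)^{-1}\big\|\le C\Lambda^{-1/10}.
$$

Now $\mathcal T(B,\Gamma)=\mathcal T(B',\Gamma_1)$, and

$$
\mathcal T(B',\Gamma_1)-\mathcal T(B,\Gamma_1)=(1+B'\Gamma_1)^{-1}(B'-B)(1+\Gamma_1B)^{-1}.
$$

Since $Pu^{-1}\le2\eta$, it follows that $\|h_{\Lambda'}-h_\Lambda\|\le C\Lambda^{-1/20}$. By the slope bound, corresponding zeros differ by at most this amount.

Summing over successive doublings, we conclude:

$$
\xi\text{ and }\xi_\Lambda\text{ are }C\Lambda^{-1/20}\text{-close outside a fraction }CT^2\Lambda^{-1/21}\text{ of the positions}.\tag{C3}
$$

This holds for all $C\le\Lambda\le\Lambda_*$ and any fixed $R$. For $\Lambda=\Lambda_*$ there are no exceptional positions.

*Counting levels.* Let $\mathsf n_\Lambda$ be the number of points of $\xi_\Lambda$ in $[-R-2,R+2]$, and now take $\eta=2R+4$. Remove from $B$ its eigenvalues of modulus above $1/64$. This is a change of rank at most $64^2\|B\|_{\rm HS}^2$.

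After the removal, (C2) allows at most $2\eta+2$ points. A change of rank $r$ in $X_\Lambda$ changes the unitary by rank at most $r$, and hence the number of eigenphases in an arc by at most $r$. So $\mathsf n_\Lambda\le C+C\|B\|^2_{\rm HS}$.

Proposition 1 gives $\langle|X_{ij}|^{2p}\rangle\le C_pT^p$. The state $|{*}\rangle$ contributes at most $CT\ell^2L^{-1/p}\ln\Lambda$ to the $L^p$ norm of $\|B\|_{\rm HS}^2$, for $p\ge2$. By Minkowski's inequality,

$$
\langle\mathsf n_\Lambda^p\rangle\le C_p(T\ln^2\Lambda)^p.\tag{C4}
$$

Let $\mathsf n$ be the number of points of $\xi$ in $[-R-1,R+1]$. For large $x$, use (C3) and (C4) with $\Lambda=\min(\lceil x^{21p}\rceil,\Lambda_*)$. The fraction of positions with $\mathsf n>x$ is then at most $C_p(Tx^{-1}\ln^2x)^p$. Hence $\langle\mathsf n^{p-1}\rangle\le C_pT^p$.

On the good positions in (C3), $|\Phi(\xi)-\Phi(\xi_\Lambda)|\le C\Lambda^{-1/20}\mathsf n^k$. By the Cauchy–Schwarz inequality, the other positions contribute at most $CT^{k+2}\Lambda^{-1/42}\ln^{2k}\Lambda$ to the average. Replacing $\xi_\Lambda$ by $\mathrm{spec}(D+X_\Lambda)$ costs at most $C\Lambda^k\ell^5/N$. This proves Proposition 2.

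### Appendix D: Gaussian replacement

We use band-limited smoothing, as in Ref. [21]. Let $\mathbf x$ be the vector of the $d\le6\Lambda^2$ entries $X_{ij}/\sqrt T$, $i\le j$, in the window. We take them in a real gauge, and attach independent uniform signs to the eigenvectors, which leaves the spectrum unchanged. For the $2\Lambda+1$ positions whose window contains the degenerate level, put $\mathbf x=0$; their contribution is negligible. Let $\mathbf y=(y_{ij})$ be as in Appendix C.

If some level index occurs an odd number of times in a monomial, its mean vanishes for both $\mathbf x$ and $\mathbf y$. Otherwise its graph has even degrees, and an Eulerian orientation turns it into a combination of closed products. Take an even $p\in[\sqrt\ell,\sqrt\ell+2]$. By Proposition 1, all moments of degree at most $p$ agree within $(C\ell)^pN^{-1/2}\le N^{-1/3}$.

The function $F(\mathbf x)=\Phi(\mathrm{spec}(D+\sqrt T\mathbf x))$ is bounded by $C\Lambda^k$. By Weyl's inequality it is Lipschitz in $\|\cdot\|_1$ with constant $C\Lambda^{k+1}$.

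Choose a probability density with a finite first moment and Fourier support in $[-1,1]$. Convolve $F$ in each coordinate with this density, scaled to width $\sigma=\Lambda^{-k-4}$. This changes $F$ by at most $C/\Lambda$. By Bernstein's inequality, every derivative of order $r$ of the result is at most $C\Lambda^k\sigma^{-r}$.

Expand the smoothed function at the origin to order $p-1$. The moduli of the coefficients sum to at most $C\Lambda^ke^{d/\sigma}$, and the remainder is at most $C\Lambda^k(\|\mathbf x\|_1/\sigma)^p/p!$. Hoeffding's inequality gives $\mathbb E\,y_{ij}^p\le(C\sqrt p)^p$, and the same bound then holds for $\mathbf x$. Hence

$$
|\mathbb EF(\mathbf x)-\mathbb EF(\mathbf y)|\le\frac C\Lambda+C\Lambda^k\Big[e^{d/\sigma}N^{-1/3}+\Big(\frac{Cd}{\sigma\sqrt p}\Big)^p\Big].
$$

This tends to zero, because $d/\sigma\le C\ell^{1/10}$ and $\sqrt p\ge\ell^{1/4}$.

Finally, the $y_{ij}$ are independent. By the mean central limit theorem [22], each can be coupled to a standard Gaussian with mean distance at most $C\sum_a|g_a|^3\le C\ell^{-1/4}$. The resulting error is at most $C\Lambda^{k+3}\ell^{-1/4}\to0$. This proves Proposition 3.

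### Appendix E: Relaxation of the equidistant spectrum

We use Theorem 2.2 of Ref. [16]. Let $\mathsf V$ be a real symmetric matrix of size $n_0$ with polynomially bounded norm. Suppose that the imaginary part of its normalized Stieltjes transform at $E+i\eta$ lies between two positive constants for $|E|\le\mathsf G$ and $\mathsf g\le\eta\le10$. Suppose also that, for some $\delta>0$,

$$
n_0^{\delta-1}\le\mathsf g\le n_0^{-\delta},\qquad\mathsf G\le n_0^{-\delta},\qquad\mathsf g\,n_0^\delta\le\mathsf t\le n_0^{-\delta}\mathsf G^2.
$$

Add to $\mathsf V$ a GOE matrix with off-diagonal variance $\mathsf t/n_0$. Then the correlation functions at energy zero, unfolded with the density of the free convolution, converge to those of the GOE.

Our $Y$ is not a GOE matrix, since its diagonal has variance one. Put $n_0=2\Lambda+1$ and $s=T/2$, and write $\sqrt TY=Y'+Y''$ with independent Gaussian summands. Here $Y''$ is a GOE matrix with off-diagonal variance $s$, and $Y'$ has zero diagonal and off-diagonal variance $s$. Take

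$$
\mathsf V=(D+Y')/n_0,\qquad\mathsf t=s/n_0,\qquad\mathsf g=T^{9/10}/n_0,\qquad\mathsf G=n_0^{-1/8}.
$$

The inequalities above hold for a $\delta$ depending on $\kappa$.

It remains to control $\mathsf m(z)=\mathrm{tr}\,G(z)$, where $G=(D+Y'-z)^{-1}$, in the region $|\mathrm{Re}\,z|\le n_0^{7/8}$, $T^{9/10}\le\eta=\mathrm{Im}\,z\le10n_0$. With respect to the underlying standard Gaussians,

$$
|\nabla\mathsf m|^2\le2s\|G^2\|_{\rm HS}^2\le T\eta^{-3}\,\mathrm{Im}\,\mathsf m.\tag{E1}
$$

Gaussian integration by parts in $(m-z)G_{mm}+\sum_jY'_{mj}G_{jm}=1$ gives

$$
(m-w)\,\mathbb EG_{mm}=1+s\,\mathrm{Cov}(\mathsf m,G_{mm})+s\,\mathbb E\big[(G^2)_{mm}-2G_{mm}^2\big],\qquad w=z+s\,\mathbb E\mathsf m.
$$

By (E1) and the Poincaré inequality, the last two terms are at most $CT^{-3/4}(1+|\mathbb E\mathsf m|)^{1/2}$.

Since $\mathrm{Im}\,w\ge\eta$, we have $\sum_m|m-w|^{-1}\le C\ln\Lambda$. Summing over $m$ first gives $|\mathbb E\mathsf m|\le C\ln\Lambda$, and then

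$$
\mathbb E\mathsf m=\sum_{|m|\le\Lambda}\frac1{m-w}+o(1),\qquad|w-z|\le CT\ln\Lambda.
$$

Up to $o(1)$, the imaginary part of this sum is the angle subtended by $[-\Lambda,\Lambda]$ at $w$. It is bounded away from zero throughout the region, and equals $\pi+o(1)$ when $|z|\le n_0^{7/8}$.

By (E1), $\sqrt{\mathrm{Im}\,\mathsf m}$ has Lipschitz constant at most $T^{-0.85}$. Gaussian concentration on a polynomial net in $z$ shows that the same two statements hold for $\mathrm{Im}\,\mathsf m$ itself, and that $\|\mathsf V\|\le n_0$, outside an event of probability at most $e^{-T}$. That event is negligible, since $|\Phi|\le Cn_0^k$.

On the complementary event, the density of the free convolution at zero is the limit of $\pi^{-1}\mathrm{Im}\,\mathsf m(w)$ as $y\downarrow0$, where now $w=iy+s\,\mathsf m(w)$ and $\mathrm{Im}\,w>0$. This equation gives $s\,\mathrm{Im}\,\mathsf m(w)\le\mathrm{Im}\,w$. The Cauchy–Schwarz inequality then gives $|w|\le y+\sqrt{sn_0}=o(n_0^{7/8})$.

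The ratio $\mathrm{Im}\,\mathsf m(x+iv)/v$ decreases in $v$, so the first of these inequalities also forces $\mathrm{Im}\,w>T^{9/10}$. The density is therefore $1+o(1)$. The cited theorem applies along every sequence of good realizations of $Y'$, and averaging over $Y'$ proves Proposition 4.
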